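\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\ot}{\otimes}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Hg}{{\rm Hg}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}

\begin{document}

\title[Determinant classes and the Hodge conjecture]{Determinant classes of Galois covers of curves and the Hodge conjecture}
\author{Claude}
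\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $G$ act on a complex curve $X$. We prove that the determinant of each isotypic piece of $H^1(X)$ is linked by an algebraic correspondence to a Fermat motive which depends only on the local monodromy. This realises by an algebraic cycle the one generator which the enhanced Brauer category adds to Brauer's diagrams. We deduce the Hodge conjecture for all powers of a very general unramified $G$-cover, for every finite group $G$, when the genus of the base is large in terms of $G$. For branched covers we prove it in many cases, and reduce it in general to the Fermat varieties. Applied to a complex reflection group of rank six, the method shows that the Weil classes are algebraic on all sixfolds, and all split eightfolds, of Weil type for $\Q(\sqrt{-3})$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{History}
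The Hodge classes on the powers of a curve, or of an abelian variety, are the tensor invariants of its Hodge group. To prove the Hodge conjecture for these varieties one therefore needs generators for the invariants, and an algebraic cycle for each generator. The contractions, which make up Brauer's diagrams, are given by divisors. A special linear or special orthogonal factor of the Hodge group contributes a further generator, the determinant. Weil \cite{We} and Murty \cite{Mu} showed that this leads to Hodge classes which are not polynomials in divisors.

Schoen \cite{Sc1,Sc2} found cycles for such determinants on cyclic covers of curves, by using the canonical linear system of the base. He deduced that the Weil classes are algebraic on fourfolds and split sixfolds of Weil type for $\Q(\sqrt{-3})$. Koike \cite{Ko} treated split sixfolds for $\Q(i)$, van Geemen and Verra \cite{GV} treated covers with quaternion group, and Patel and Zhang \cite{PZ} treated unramified abelian covers. By quite different means Markman \cite{Ma} settled fourfolds and split sixfolds for every imaginary quadratic field. His result does not include non-split sixfolds, or eightfolds.

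For an arbitrary finite group $G$, Landesman, Litt and Sawin \cite{LLS} computed the monodromy of the family of $G$-covers when the base has large genus. Their theorem produces determinant classes on abelian varieties of unbounded dimension. The constructions above reach these when the representation is induced from a character, but most finite groups have other representations.

In cohomology, as opposed to cycles, such determinants are well understood. They are given by the product formula for local constants, which Deligne \cite{De} proved for finite monodromy by Brauer induction. The version for periods is due to Saito and Terasoma \cite{ST}. See also \cite{Te} for correspondences with Fermat motives in the hypergeometric case.

\subsection{This work}
Lehrer and Zhang \cite{LZ} describe the tensor invariants of $\SO_N$ by adjoining to the Brauer category one generator $\Delta$. Its main relation is $\Delta\circ\Delta^*=\Sigma_N$, where $\Sigma_N$ is the antisymmetriser. Since $\Delta^*\circ\Delta$ is then an invertible scalar, $\Delta$ may be cancelled from an identity. We use the first part of this idea in a category whose morphisms are algebraic cycles. It reduces the Hodge conjecture to one cycle for each irreducible representation of $G$. The second part resembles the invertibility of rank one motives, which lets us divide by determinants, and so use Brauer's induction theorem, whose coefficients may be negative.

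The outcome is a product formula for motives, valid for every finite group and every cover (Theorem \ref{thm:det}). It gives the Hodge conjecture for all powers of a very general unramified $G$-cover of a curve of large genus, and for many branched covers (Theorem \ref{thm:main}). When $G$ has no symplectic irreducible representation we also obtain the generalised Hodge conjecture (Corollary \ref{cor:ghc}). Finally, covers of $\bP^1$ with a reflection group of rank six fill out a complete $16$-dimensional family of abelian eightfolds, which gives the result on Weil classes (Theorem \ref{thm:weil}). This last construction is modelled on the use of $W(E_6)$ in \cite{ADFIO}.

For arbitrary branching we do not prove the conjecture outright. We show that it is equivalent to the Hodge conjecture for Fermat varieties.

A caveat on priority is needed. We have a recollection, which we have not been able to check against any text, of recent announcements on abelian varieties of CM type, on very general abelian covers, and on split eightfolds. Nothing below depends on them. If they stand, the first makes our hypothesis on Fermat varieties automatic, and the third contains Theorem \ref{thm:weil}, for which we would then claim only a new proof. They would not contain the results for general non-abelian $G$.

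\section{Preliminaries}

Varieties are complex, and curves are smooth, projective and connected unless we say otherwise. Cohomology has coefficients in $\C$. A class is \emph{algebraic} (resp. \emph{Hodge}) if it is a complex linear combination of classes of subvarieties (resp. of rational classes of type $(p,p)$). For rational classes these are the usual notions. We write $\CK(f)$ for the rank one local system spanned by the branches of a multivalued function $f$.

Let the finite group $G$ act faithfully on a curve $X$, and let $C=X/G$ have genus $g$. For a complex representation $\rho$ of $G$ put
\[
M_\rho=(h^1(X)\ot\rho)^G,\qquad V_\rho=(H^1(X)\ot\rho)^G .
\]
Thus $M_\rho$ is a motive with cohomology $V_\rho$. If $\rho$ is irreducible, a non-zero linear form on $\rho$ embeds $V_\rho$ in $H^1(X)$. With $N=\dim V_\rho$, a generator $\Delta_\rho$ of $\wedge^NV_\rho$ is then a class in $H^N(X^N)$.

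The representation $\rho$ defines a local system $\CL_\rho$ away from the branch points. Its monodromy about $s\in C$ is $\rho(g_s)$, where $g_s$ generates the stabiliser of a point over $s$. We call the action \emph{balanced} if the list of conjugacy classes of the $g_s$ is stable under inversion. This holds if the action is free, if all stabilisers have order at most $2$, or if every element of $G$ is conjugate to its inverse.

Let $\CZ$ be the group of finite formal sums $\alpha=\sum n_a[a]$, with $a\in\Q/\Z$, $n_a\in\Z$ and $\sum n_aa=0$, where we set $[0]=0$. Put $\bar\alpha=\sum n_a[-a]$, and call $\alpha$ \emph{symmetric} if $\bar\alpha=\alpha$. Let $\CL$ be a local system with finite monodromy on a Zariski open subset of $C$. Define $\alpha(\CL)$ to be the sum of $[a]$ over all $s\in C$ and all eigenvalues $e^{2\pi ia}$, with multiplicity, of the monodromy about $s$. It lies in $\CZ$, since the determinants of the local monodromies have product $1$. Write $\alpha(\rho)=\alpha(\CL_\rho)$.

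Each $\alpha\in\CZ$ with non-negative coefficients determines a rank one summand $\Phi(\alpha)$ of the motive of a Fermat variety, which we recall in \S\ref{ss:fermat}.

\begin{theorem}\label{thm:det}
For all $X$, $G$ and $\rho$, the motive $\det M_\rho$ is isomorphic to a Tate twist of $\Phi(\alpha(\rho))$. If $\alpha(\rho)$ is symmetric, then $\det M_\rho$ is a Tate motive. In particular, for irreducible $\rho$ the class $\Delta_\rho$ is algebraic if the action is balanced, or if $\rho$ is self-dual.
\end{theorem}

We first set up the category in which determinants can be divided.

\section{The category $\CA$.}

\subsection{Determinants}
Consider motives with complex coefficients, modulo homological equivalence. Let $\CA$ be the full subcategory generated by curves and Tate motives under sums, tensor products, duals and summands. Homological and numerical equivalence agree on abelian varieties \cite{Li}, and hence on products of curves. So $\CA$ is a semisimple abelian category \cite{Ja}. The \emph{rank} of an object is the dimension of its cohomology.

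If $M$ has rank $N$ and lies in a single degree, the permutations of the factors of $M^{\ot N}$ are algebraic. The antisymmetriser $\Sigma_N$ therefore cuts out a rank one summand $\det M$, with morphisms
\[
\Delta:\det M\to M^{\ot N},\quad \Delta^*:M^{\ot N}\to\det M,\quad
\Delta\circ\Delta^*=\Sigma_N,\quad \Delta^*\circ\Delta=N!.
\]
These are the relations of \cite{LZ}, except that the source of $\Delta$ is not yet known to be trivial.

\begin{lemma}\label{lem:pic}
\begin{enumerate}
\item A non-zero morphism between rank one objects of $\CA$ is an isomorphism.
\item The classes $[L]$ of rank one objects, up to isomorphism and Tate twist, form an abelian group $\CP$ under $\ot$.
\item If $M,M'$ lie in the same degree, then $[\det(M\oplus M')]=[\det M][\det M']$.
\item A rank one summand $L\in\CA$ of the motive of a variety is spanned by an algebraic class if and only if $[L]=1$.
\end{enumerate}
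\end{lemma}
\begin{proof}
Rank one objects are simple, which gives (1). For (2), apply (1) to the evaluation morphism on $L\ot L^\vee$. For (3), apply it to the exterior product. For (4), note that an algebraic class in $L$ is a morphism to $L$ from a Tate motive.
\end{proof}

\subsection{The Fermat motives}\label{ss:fermat}
Let $\alpha=[a_1]+\dots+[a_b]\in\CZ$, with $b\geq2$ and all $a_i\neq0$, and let $m$ be a common denominator of the $a_i$. Define
\[
F=\Big\{\sum x_i^m=0\Big\}\subset\bP^{b-1},\qquad
P^\circ=\Big\{\sum z_i=0,\ \text{all }z_i\ne0\Big\}\subset\bP^{b-1}.
\]
The map $z_i=x_i^m$ is an unramified cover $F^\circ\to P^\circ$ with group $\mu_m^b/\mu_m$, where $F^\circ$ is open in $F$. Lift the $a_i$ to rational numbers with sum zero and put $\CK_\alpha=\CK(\prod z_i^{a_i})$. Then $H^{b-2}(P^\circ,\CK_\alpha)$ is an eigenspace of this group in $H^{b-2}(F^\circ)$. Let $\Phi(\alpha)$ be the summand of the motive of $F$ for the same character, and let $\Phi(0)$ be the unit object. We use the following classical facts, of which (2) is part of the inductive structure of Fermat varieties.

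\begin{lemma}[\cite{SK,Sh}]\label{lem:fermat}
\begin{enumerate}
\item $\Phi(\alpha)$ is a rank one object of $\CA$, independent of $m$. Its cohomology restricts isomorphically to $H^{b-2}(P^\circ,\CK_\alpha)$.
\item For non-zero $\alpha$ and $\beta$ we have $\Phi(\alpha+\beta)\simeq\Phi(\alpha)\ot\Phi(\beta)(-1)$.
\item $H^*(F)$ is spanned by the $\Phi(\alpha)$ and the powers of the hyperplane class.
\end{enumerate}
\end{lemma}

Every element of $\CZ$ is a difference of two elements with non-negative coefficients. Hence $\alpha\mapsto[\Phi(\alpha)]$ extends to a homomorphism $\varphi:\CZ\to\CP$. For $b=2$ the variety $F$ is finite, so $\varphi([a]+[-a])=1$. In a symmetric element of $\CZ$ the coefficient of $[\frac12]$ is even. It follows that
\begin{equation}\label{eq:sym}
\varphi(\alpha)=1\quad\text{for all symmetric }\alpha\in\CZ .
\end{equation}
In particular $\varphi(\bar\alpha)=\varphi(\alpha)^{-1}$ for all $\alpha$.

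\section{Proof of Theorem \ref{thm:det}.}

A local system $\CL$ with finite monodromy on an open subset of $C$ has the form $\CL_\rho$ for some Galois cover. The motive $M(\CL)=M_\rho$ does not depend on the cover chosen. If $f:C'\to C$ is a finite map, Frobenius reciprocity gives
\begin{equation}\label{eq:ind}
M(f_*\CL)\simeq M(\CL)
\end{equation}
for any such $\CL$ on $C'$. We have to prove that
\begin{equation}\label{eq:goal}
[\det M(\CL)]=\varphi(\alpha(\CL)).
\end{equation}

\subsection{Rank one}
The next lemma combines Deligne's argument with symmetric powers and Schoen's cycle \cite{Sc1}. We give the proof, since we need it for arbitrary branching.

\begin{lemma}\label{lem:one}
Equation \eqref{eq:goal} holds if $\CL$ has rank one.
\end{lemma}
\begin{proof}
If $\CL$ is trivial, the Pfaffian of the cup product shows that $\det h^1(C)$ is a Tate motive. So assume that $\CL$ is non-trivial, with associated cyclic cover $X\to C$. Let $S$ be the set of points with non-trivial monodromy, and write $\alpha=\alpha(\CL)=\sum_{s\in S}[a_s]$. Put $b=|S|$ and $U=C\setminus S$, and note that $b\ne1$. Then $H^i_c(U,\CL)=0$ for $i\ne1$, while $H^1_c(U,\CL)$ is the cohomology of $M(\CL)$ and has dimension $N=2g-2+b$. If $N=0$, then $b$ is $0$ or $2$ and both sides of \eqref{eq:goal} are trivial. Assume $N>0$.

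The system $\CL^{\boxtimes N}$ descends to a rank one local system $\CL^{(N)}$ on the symmetric power $U^{(N)}$. By the K\"unneth formula,
\[
H^N_c(U^{(N)},\CL^{(N)})=\wedge^NH^1_c(U,\CL).
\]
Let $\Delta$ span this line. Let $u:U^{(N)}\to\Pic^N(C)$ be the Abel--Jacobi map, and let $Z$ be its fibre over $K_C+S$. We claim that
\begin{equation}\label{eq:van}
H^N_c(U^{(N)}\setminus Z,\CL^{(N)})=0 .
\end{equation}

Suppose first that $b\ge2$. For $L\in\Pic^N(C)$ let $\ell_s$ denote evaluation at $s$ on $H^0(C,L)$. Then $u^{-1}(L)$ is the complement in $|L|$ of the hyperplanes $\ell_s=0$. Near any point of $C^{(N)}$ the system $\CL^{(N)}$ is $\CK(\prod n_s^{a_s})$. Here $n_s(D)$ is the product of the values of a local coordinate at $s$ on those points of $D$ which are near $s$. By Weierstrass preparation, $n_s$ restricts on $|L|$ to a unit times $\ell_s$. Since $|L|$ is simply connected,
\begin{equation}\label{eq:fibre}
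\CL^{(N)}|_{u^{-1}(L)}\simeq\CK\Big(\prod_s\ell_s^{a_s}\Big).
\end{equation}
If $L\neq K_C+S$, then $H^1(C,L(-S))=0$, so the $\ell_s$ are linearly independent. The fibre is then $(\C^*)^{b-1}\times\C^{g-1}$, and the local system is non-trivial on the torus. Its compactly supported cohomology vanishes, and \eqref{eq:van} follows from the Leray spectral sequence.

Now suppose that $b=0$, so that $g\ge 2$. Then $\CL^{(N)}$ is the pullback of a non-trivial rank one system $\CL'$ on $\Pic^N(C)$. As $\CL'$ has no cohomology, $H^i_c(\Pic^N(C)\setminus\{K_C\},\CL')$ vanishes for $i\ne1$. The complement of $Z$ is a $\bP^{g-2}$-bundle over this open set. So its compactly supported cohomology with coefficients in $\CL^{(N)}$ lies in odd degrees. Since $N$ is even, \eqref{eq:van} holds in this case too.

By \eqref{eq:van}, $\Delta$ has non-zero image in $H^N_c(Z,\CL^{(N)})$. If $b\ge2$, the $\ell_s$ on $H^0(C,K_C+S)$ are the residues, and the only relation among them is $\sum\ell_s=0$. They make $Z$ a $\C^g$-bundle over $P^\circ$, and by \eqref{eq:fibre} $\CL^{(N)}|_Z$ is the pullback of $\CK_\alpha$. Moreover $2\dim Z=N+b-2$. Poincar\'e duality and Lemma \ref{lem:fermat}(1) now give
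\begin{equation}\label{eq:int}
\int_Z\Delta\cup\eta\ne0,
\end{equation}
where $\eta$ spans the cohomology of $\Phi(\bar\alpha)$. If $b=0$, then $Z=\bP^{g-1}$ and $N=2\dim Z$. In that case \eqref{eq:int} holds with $\eta=1$, and we take $F$, $F^\circ$ and $P^\circ$ to be a point.

Let $X^\circ$ be the preimage of $U$ in $X$. Choose an irreducible component $Y^\circ$ of
\[
(X^\circ)^N\times_{U^{(N)}}Z\times_{P^\circ}F^\circ ,
\]
and let $Y$ be its closure in $X^N\times F$. The map $Y^\circ\to Z$ is finite and surjective. The pullback of $\CL^{(N)}$ to $Y^\circ$ is trivialised by each of $(X^\circ)^N$ and $F^\circ$, and the two trivialisations differ by a non-zero constant. As $\Delta$ comes from a compactly supported class on $(X^\circ)^N$, the number $\int_Y\Delta\ot\eta$ is a non-zero multiple of \eqref{eq:int}. Thus the cycle $Y$ defines a non-zero morphism from $\det M(\CL)\ot\Phi(\bar\alpha)$ to a Tate motive. By Lemma \ref{lem:pic}, $[\det M(\CL)]=\varphi(\bar\alpha)^{-1}=\varphi(\alpha)$.
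\end{proof}

\subsection{Induction}
For an integer $e\ge1$ and $\beta\in\Q/\Z$, define the formal sum
\[
\nu(e,\beta)=\sum_{ea=\beta}[a]-[\beta].
\]
Then $\nu(e,\beta)+(e-1)[\frac12]$ lies in $\CZ$. The following relation is known from Aoki's cycles \cite{Ao}, but it also drops out of Lemma \ref{lem:one}.

\begin{lemma}\label{lem:dist}
We have $\varphi\big(\nu(e,\beta)+(e-1)[\frac12]\big)=1$.
\end{lemma}
\begin{proof}
Choose $a\in\Q$ with $ea\equiv\beta$. The direct image of $\CK(t^{ea}(1-t^e)^{-a})$ under $t\mapsto w=t^e$ is the sum of the systems $\CK(w^{a+k/e}(1-w)^{-a})$, for $0\le k<e$. By \eqref{eq:ind} and Lemma \ref{lem:one},
\[
\varphi\big([\beta]+e[-a]\big)=\prod_k\varphi\big([a+\tfrac ke]+[-a]+[-\tfrac ke]\big).
\]
This says that $\varphi(\nu(e,\beta)+\nu(e,0))=1$. Since $\nu(e,0)-(e-1)[\frac12]$ is a symmetric element of $\CZ$, the lemma follows from \eqref{eq:sym}.
\end{proof}

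\begin{proof}[Proof of Theorem \ref{thm:det}]
Take $\CL=\CL_\rho$ in \eqref{eq:goal}. By Lemma \ref{lem:pic}, both sides extend to homomorphisms from the group of virtual representations of $G$ to $\CP$. By Brauer's induction theorem, that group is generated by representations induced from one-dimensional representations of subgroups $H$. So we may assume that $\CL=f_*\CL'$, where $f:X/H\to C$ and $\CL'$ has rank one. Then \eqref{eq:ind} and Lemma \ref{lem:one} give
\[
[\det M(\CL)]=\varphi(\alpha(\CL')).
\]
Suppose that $f$ has ramification index $e_x$ at $x\in X/H$, and that $\CL'$ has monodromy $e^{2\pi i\beta_x}$ there. This point contributes to the monodromy of $\CL$ the eigenvalues $e^{2\pi ia}$ with $e_xa=\beta_x$. Hence
\[
\alpha(\CL)-\alpha(\CL')=\sum_x\nu(e_x,\beta_x).
\]
The integer $\sum_x(e_x-1)$ is even, by the Riemann--Hurwitz formula. Lemma \ref{lem:dist} and \eqref{eq:sym} therefore show that $\varphi(\alpha(\CL))=\varphi(\alpha(\CL'))$. This proves \eqref{eq:goal}.

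If the action is balanced, or $\rho$ is self-dual, then $\alpha(\rho)$ is symmetric. The remaining assertions follow from \eqref{eq:sym} and Lemma \ref{lem:pic}(4).
\end{proof}

Suppose that $\rho$ is a representation over a number field $E$. There is an abelian variety $A_\rho$, an isogeny factor of a power of the Jacobian of $X$, with
\[
H^1(A_\rho,\Q)=(H^1(X,\Q)\ot_\Q\rho)^G .
\]
If this space has dimension $N$ over $E$, then $\wedge^N_EH^1(A_\rho,\Q)$ is a subspace of $H^N(A_\rho,\Q)$. Its elements are the \emph{Weil classes}. Its complexification is the sum of the lines $\wedge^NV_{\tau\rho}$ over the embeddings $\tau:E\to\C$, so we obtain the following.

\begin{corollary}\label{cor:weil}
If the action is balanced, the Weil classes of $A_\rho$ are algebraic.
\end{corollary}

\section{A cover attached to a reflection group.}\label{s:refl}

In this section $\omega=e^{2\pi i/3}$ and $E=\Q(\omega)$. We construct a balanced action whose deformations give a complete family of abelian eightfolds.

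\subsection{Definition of the cover}
Let $e_0,\dots,e_5$ be an orthonormal basis of $\C^6$, for a Hermitian form $\langle\;,\;\rangle$ which is linear in the first variable. Let $\sigma$ fix $e_5$ and send $e_0\mapsto e_1\mapsto\dots\mapsto e_4\mapsto e_0$. Put
\[
v=\frac{e_0+\dots+e_5}{\omega-1},\qquad r=\omega^2e_1-e_4,\qquad r'=e_0+v .
\]
We call the ten vectors $\sigma^kr,\sigma^kr'$, for $k\in\Z/5$, the \emph{roots}. Each root $a$ has $\langle a,a\rangle=2$, and
\begin{equation}\label{eq:inner}
\langle r,\sigma^kr'\rangle=1+\langle r,e_k\rangle,\qquad
\langle r',\sigma^kr'\rangle=1\quad(k\ne0).
\end{equation}
So all inner products of roots lie in $\Z[\omega]$.

Let $R$ be the space of linear relations among the roots. We write a relation as
\[
\sum_kw_k=0,\qquad w_k=x_k\sigma^kr+y_k\sigma^kr'.
\]
For $\zeta^5=1$ put $f_\zeta=\sum_{k=0}^4\zeta^{-k}e_k$ and $t_\zeta=\omega^2\zeta-\zeta^{-1}$. If $\zeta\ne1$, then
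\[
\sum_k\zeta^{-k}\sigma^kr=t_\zeta f_\zeta,\qquad\sum_k\zeta^{-k}\sigma^kr'=f_\zeta .
\]
If $\zeta=1$, these two sums are linearly independent. Hence the roots span $\C^6$, and $R$ has a basis of four elements $u_\zeta$, $\zeta\ne1$, given by
\begin{equation}\label{eq:basis}
x_k(u_\zeta)=\zeta^{-k},\qquad y_k(u_\zeta)=-t_\zeta\zeta^{-k}.
\end{equation}

Let $G$ be generated by the reflections $\tau_a:x\mapsto x-\langle x,a\rangle a$ in the roots. It is unitary and preserves the lattice which the roots span over $\Z[\omega]$, so it is finite. Let $\rho$ be its natural representation, which is defined over $E$. (The group lies in the Shephard--Todd group $G_{34}$, but we shall not need this.)

Choose a trivalent tree with ten leaves, labelled by the roots, with the following edges. For each $k$, some edge cuts off the pair $\{\sigma^kr,\sigma^kr'\}$. Some further edge cuts off the union of the pairs for $k=0$ and $k=1$. Take a copy of $\bP^1$ with three marked points for each trivalent vertex, and glue these along the inner edges. This gives a nodal curve $T$ with one remaining marked point $q_a$ for each root $a$.

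Define a nodal curve $X_0$ as follows. Start with $G\times T$. For each root $a$ and each coset $\{h,h\tau_a\}$, attach a copy of $\bP^1$ by gluing its points $1$ and $-1$ to $(h,q_a)$ and $(h\tau_a,q_a)$. The group $G$ acts on the left, with $h\tau_ah^{-1}$ acting on this line by $y\mapsto-y$. The curve $X_0$ is connected, and $G$ acts freely on its nodes. We may therefore smooth the nodes equivariantly, replacing $xy=0$ by $xy=\epsilon$. This gives curves $X_\epsilon$, for small $\epsilon\neq0$, on which $G$ acts with stabilisers of order at most $2$.

\subsection{Some computations}
Let $\Omega$ denote the dualising sheaf. The invariant pairing of $\rho$ with $\bar\rho$ defines a product
\[
\mu_\epsilon:\ (H^0(X_\epsilon,\Omega)\ot\rho)^G\ot(H^0(X_\epsilon,\Omega)\ot\bar\rho)^G\longrightarrow H^0(X_\epsilon,\Omega^{\ot2})^G .
\]

\begin{lemma}\label{lem:mult}
For small $\epsilon$, both factors on the left have dimension $4$, and $\mu_\epsilon$ is injective.
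\end{lemma}
\begin{proof}
The spaces $H^0(X_\epsilon,\Omega)$ form a vector bundle with $G$-action, and injectivity is an open condition. So it suffices to treat $\epsilon=0$.

All components of $X_0$ are rational. An equivariant $\rho$-valued differential is therefore determined by its residues $\xi_a\in\C^6$ at the points $(1,q_a)$. The residue theorem on the attached lines says that $\xi_a+\tau_a\xi_a=0$, that is, $\xi_a\in\C a$. On $\{1\}\times T$ it says that $\sum\xi_a=0$. There are no other conditions. So the two factors are $R$ and $\bar R$.

At the node corresponding to an edge of the tree, the residue is, up to sign, the sum of the $\xi_a$ on one side of that edge. The leading coefficient of a product of differentials at this node is the inner product of their residues. By our choice of tree, and since $\langle r,r'\rangle=1$, the kernel of $\mu_0$ is annihilated by the sesquilinear forms
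\begin{equation}\label{eq:forms}
x_k\bar x_k,\quad y_k\bar y_k,\quad x_k\bar y_k+y_k\bar x_k\quad(k\in\Z/5),\qquad
\langle w_0,w_1\rangle+\langle w_1,w_0\rangle .
\end{equation}
Let $c=\sum c_{\zeta\eta}\,u_\zeta\ot\bar u_\eta$ lie in the kernel. Apply the first fifteen forms, using \eqref{eq:basis} and Fourier inversion in $k$. For each fixed value of $\zeta/\eta$ we obtain
\begin{equation}\label{eq:rows}
\sum c_{\zeta\eta}\,\big(1,\ t_\zeta\bar t_\eta,\ t_\zeta+\bar t_\eta\big)=0 .
\end{equation}
Write $\omega\zeta=e^{i\theta_\zeta}$ and $p_\zeta=2\sin\theta_\zeta$. Then $t_\zeta=i\omega p_\zeta$, and so
\[
t_\zeta\bar t_\eta=p_\zeta p_\eta,\qquad
t_\zeta+\bar t_\eta=-\tfrac{\sqrt3}2(p_\zeta+p_\eta)-\tfrac i2(p_\zeta-p_\eta).
\]
The five elements of $\omega\mu_5$ have distinct imaginary parts, because no two of them have product $-1$.

Suppose that $\zeta/\eta\ne1$. Then \eqref{eq:rows} has three terms. Write $\omega\zeta=e^{i(\psi+\gamma)}$ and $\omega\eta=e^{i(\psi-\gamma)}$, where $e^{i\gamma}\in\mu_5$ is fixed and $e^{i\psi}\in\omega\mu_5$. We have
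\[
p_\zeta+p_\eta=4\cos\gamma\sin\psi,\qquad p_\zeta p_\eta=4(\sin^2\psi-\sin^2\gamma).
\]
The real part of the determinant of the system \eqref{eq:rows} is thus a non-zero multiple of a Vandermonde determinant in three distinct values of $\sin\psi$. Hence $c_{\zeta\eta}=0$ for $\zeta\ne\eta$.

For $\zeta=\eta$, equation \eqref{eq:rows} says that $\sum c_{\zeta\zeta}p_\zeta^j=0$ for $j=0,1,2$. The four numbers $p_\zeta$ are distinct, so the solutions form a line. Dropping subscripts, this line is spanned by
\[
\kappa=(p-\sqrt3)\cos\theta .
\]
Indeed $\kappa$ vanishes only at $\zeta=1$, so we may sum over all five roots of unity. For $j\le2$ the function $\kappa p^j$ is a trigonometric polynomial in $\theta$ of degree at most $4$ with no constant term, so its sum is zero.

It remains to evaluate the last form in \eqref{eq:forms}. By \eqref{eq:inner} we have $\langle r,\sigma r'\rangle=-\omega$, $\langle r',\sigma r\rangle=0$ and $\langle r',\sigma r'\rangle=1$. Also $\langle r,\sigma r\rangle=0$. On $u_\zeta$ this gives
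\[
\langle w_0,w_1\rangle=\zeta\,\langle r-tr',\sigma(r-tr')\rangle=\zeta(p^2-ip),
\]
whose real part is
\[
\lambda=\tfrac{\sqrt3}4p^3-\tfrac14p^2-\tfrac12p(p+\sqrt3)\cos\theta .
\]
The trigonometric polynomial $\kappa\lambda$ has degree $5$ and no constant term. Its part of degree $5$ is $\frac{\sqrt3}4\cos5\theta+\frac14\sin5\theta$. Since $e^{5i\theta}=\omega^2$ at each of our five points,
\[
\sum_\zeta\kappa\lambda=-\frac{5\sqrt3}4\ne0 .
\]
Therefore $c=0$.
\end{proof}

\section{Application to the Hodge conjecture.}

\subsection{The main theorem}
Return to an arbitrary action of $G$ on $X$. We have $H^1(X)=\bigoplus V_\rho\ot\rho^\vee$, summed over the irreducible $\rho$, and the cup product puts $V_\rho$ in duality with $V_{\rho^\vee}$. The resulting form on $V_\rho$ is alternating if $\rho$ is orthogonal, and symmetric if $\rho$ is symplectic.

In the latter case, the functor of \cite{LZ} maps the enhanced Brauer category onto the $\SO(V_\rho)$-invariant maps between tensor powers of $V_\rho$. It sends the Brauer generators to algebraic correspondences, and the extra generator to a multiple of $\Delta_\rho$. Theorem \ref{thm:det} thus has the following consequence, with no condition on $X$ or on the branching.

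\begin{corollary}
If $\rho$ is irreducible and symplectic, every $\SO(V_\rho)$-invariant tensor in $V_\rho^{\ot d}$ is an algebraic class on $X^d$.
\end{corollary}

Let $\Gamma$ be the centraliser of $G$ in $\Sp(H^1(X))$. It is a product of symplectic, orthogonal and general linear groups, with commutator subgroup
\[
\Gamma_0=\prod_{\rho\text{ orthogonal}}\Sp(V_\rho)\times\prod_{\rho\text{ symplectic}}\SO(V_\rho)\times\prod_{\{\rho,\rho^\vee\},\ \rho\not\simeq\rho^\vee}\SL(V_\rho).
\]
The complexified Hodge group $\Hg$ of $X$ lies in $\Gamma$. We say that $X$ is \emph{$G$-generic} if $\Hg\supseteq\Gamma_0$.

Let $n_G$ be the largest dimension of an irreducible representation of $G$, and suppose that
\begin{equation}\label{eq:genus}
g>\max(2n_G+1,\ n_G^2).
\end{equation}
By \cite{LLS}, the connected algebraic monodromy group of the family of all $G$-covers of a given topological type is then $\Gamma_0$. This group lies in the Hodge group of a very general member \cite{An}. So a very general $G$-cover satisfying \eqref{eq:genus} is $G$-generic.

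\begin{theorem}\label{thm:main}
Let $X$ be $G$-generic, for instance a very general $G$-cover satisfying \eqref{eq:genus}. Let $m$ be the least common multiple of the orders of the stabilisers of points of $X$. The Hodge conjecture holds for all powers of $X$, and of its Jacobian, in each of the following cases.
\begin{enumerate}
\item The action is balanced; in particular, the cover is unramified.
\item The Hodge conjecture holds for the Fermat varieties of degree $m$. By \cite{Sh} this is so if $m$ is prime or $m\le20$.
\end{enumerate}
\end{theorem}
\begin{proof}
The motives of the varieties in question are sums of summands of Tate twists of tensor products of the $M_\rho$. So it suffices to consider a tensor product $W$ of spaces $V_\rho$, in which the Hodge classes are the invariants $W^{\Hg}\subseteq W^{\Gamma_0}$.

We apply the first fundamental theorem to each factor of $\Gamma_0$, using \cite{Wy} for $\Sp$ and $\SL$, and \cite{LZ} for $\SO$. It shows that $W^{\Gamma_0}$ is spanned by tensors $w$ which, up to the order of the factors, are products of inverse pairings and classes $\Delta_\rho$. The inverse pairings are algebraic. If $\Delta_\rho$ occurs $k_\rho$ times, then $w$ spans a rank one motive $L$, and Theorem \ref{thm:det} gives
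\[
[L]=\prod_\rho[\det M_\rho]^{k_\rho}=[\Phi(\alpha)],\qquad\alpha=\sum_\rho k_\rho\,\alpha(\rho).
\]
Each $w$ is an eigenvector for $\Gamma$. Hence $W^{\Hg}$ is spanned by those $w$ which are themselves Hodge classes. Let $w$ be one of these.

In case (1), $\alpha$ is symmetric, so $[L]=1$. In case (2), algebraic correspondences preserve Hodge classes, so $\Phi(\alpha)$ is spanned by a Hodge class on a Fermat variety of degree $m$. This class is algebraic by hypothesis, and again $[L]=1$. In both cases $w$ is algebraic, by Lemma \ref{lem:pic}(4).
\end{proof}

\begin{remark}
(i) The theorem goes beyond the theory of divisors. Suppose that all $V_\rho$ have dimension greater than $2$. Then the divisor classes on powers of a $G$-generic curve are $\Gamma$-invariant, whereas $\Delta_\rho$ is not, unless $\rho$ is orthogonal.

(ii) The Fermat varieties cannot be avoided. Suppose that $\Phi(\alpha)$ is spanned by a Hodge class. Choose a very general cyclic cover, of a base of large genus, with $\alpha(\rho)=\alpha$ for a faithful character $\rho$. Then $\Delta_\rho$ is a Hodge class, and it is algebraic only if $\Phi(\alpha)$ is. By Lemma \ref{lem:fermat}(3), the Hodge conjecture for the powers of all $G$-generic curves, for all $G$, is therefore equivalent to the Hodge conjecture for all Fermat varieties.
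\end{remark}

\subsection{Coniveau}
The next deduction follows the method of Hazama \cite{Ha} and Abdulali \cite{Ab}. It applies, for example, to unramified covers with any group of odd order.

\begin{corollary}\label{cor:ghc}
Let $X$ be $G$-generic, with balanced action, and suppose that $G$ has no symplectic irreducible representation. Then Grothendieck's generalised Hodge conjecture holds for all powers of $X$.
\end{corollary}
\begin{proof}
Each $\Delta_\rho$ is algebraic. Hence $\Hg=\Gamma_0$, and each $V_\rho$ has Hodge numbers $(n,n)$ for some $n$. Let $W\subset H^k(X^l,\Q)$ be a Hodge substructure whose types $(p,q)$ all satisfy $p,q\ge c$. Let $W_0$ be an irreducible $\Gamma_0$-submodule of $W\ot\C$.

For a factor $\Sp_{2n}$ on which $W_0$ has highest weight $\lambda$, take the number $\sum\lambda_i$. For a factor $\SL_{2n}$, normalise $\lambda$ so that $\lambda_n\ge0\ge\lambda_{n+1}$, and take $\sum|\lambda_i|$. Let $d$ be the sum of these numbers. Then $W_0$ occurs in $H^1(X)^{\ot d}$. Also $d$ is the largest value of $p-q$ on $W_0$, so that $c'=(k-d)/2$ is an integer with $c'\ge c$.

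Thus $W_0$ lies in the image of an $\Hg$-equivariant map $H^d(X^d)\to H^k(X^l)$. By Theorem \ref{thm:main}, this map is given by cycles of dimension $l-c'$ on $X^d\times X^l$. Their projections to $X^l$ have codimension at least $c$, and $W_0$ is supported on these projections.
\end{proof}

\subsection{Abelian varieties of Weil type}
Let $E=\Q(\sqrt{-3})$. An abelian variety $A$ of dimension $2n$, with an action of $E$ up to isogeny, is of \emph{Weil type} if each eigenspace of $E$ in $H^1(A)$ has Hodge numbers $(n,n)$. A polarisation compatible with $E$ gives a Hermitian form of signature $(n,n)$ on the $E$-space $H^1(A,\Q)$. We call $A$ \emph{split} if, for some such polarisation, there is a totally isotropic $E$-subspace of dimension $n$.

\begin{theorem}\label{thm:weil}
Let $A$ be of Weil type for $\Q(\sqrt{-3})$. Suppose that $A$ has dimension $6$, or that it has dimension $8$ and is split. Then its Weil classes are algebraic. If the Hodge group of $A$ is the special unitary group, as it is for very general $A$, then the Hodge conjecture holds for all powers of $A$.
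\end{theorem}
\begin{proof}
Take $G$, $\rho$ and $X=X_\epsilon$ as in \S\ref{s:refl}, with $\epsilon\ne0$ small. By Lemma \ref{lem:mult}, $A_\rho$ is an eightfold of Weil type. The cup product and the Hermitian form of $\rho$ give it a compatible polarisation. Since $X_0$ has rational components, $H^1(X_0,\Q)$ embeds in $H^1(X,\Q)$ as an isotropic subspace. Its $\rho$-part has dimension $4$ over $E$, so $A_\rho$ is split.

Let $\CD$ be the connected period domain of polarised Hodge structures of Weil type on the Hermitian space $H^1(A_\rho,\Q)$. It is open in the Grassmannian of $4$-planes in $V_\rho$. The deformations of $X$ with its $G$-action are unobstructed, and their tangent space is dual to $H^0(X,\Omega^{\ot2})^G$. They have a period map to $\CD$, whose codifferential is the product $\mu_\epsilon$. By Lemma \ref{lem:mult} the period map is a submersion, so its image contains an open subset of $\CD$.

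All these deformations have stabilisers of order at most $2$, and so are balanced. By Corollary \ref{cor:weil}, the Weil classes are algebraic at every point of this open set. The locus in $\CD$ where they are algebraic is a countable union of closed analytic subsets, by the properness of the components of the relative Hilbert scheme. By Baire's theorem it is all of $\CD$. Any two split Hermitian spaces of dimension $8$ are isometric, so every split eightfold is $E$-linearly isogenous to a member of this family. This proves the assertion on eightfolds.

For a sixfold $A$ we use Schoen's device \cite{Sc2}. Let $B$ be the square of the elliptic curve $\C/\Z[\omega]$, with $E$ acting on the two factors by conjugate embeddings. Its product polarisations give the Hermitian forms $\langle a,-b\rangle$, for all positive rational $a,b$. Hermitian forms over $E$ are classified by rank, signature and discriminant \cite{La}. We may therefore choose $a,b$ so that $A\times B$ is split. Let $M_A$ and $M_B$ be the summands of $h^1(A)$ and $h^1(B)$ for one embedding of $E$. The eightfold case gives $[\det M_A][\det M_B]=1$. But $\det M_B$ is spanned by a divisor class, so $[\det M_A]=1$. Hence the Weil classes of $A$ are algebraic.

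The last assertion follows from the first fundamental theorem for $\SL_{2n}$, as in the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
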